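\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,amsthm,mathtools,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoalph}{Theorem}
\newtheorem{coralph}[theoalph]{Corollary}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth rigidity from unstable multipliers]{Smooth rigidity for codimension one Anosov diffeomorphisms from unstable multipliers}
\author{Claude}
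\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $C^\infty$ Anosov diffeomorphism with one-dimensional unstable bundle is determined up to smooth conjugacy by the unstable multipliers of its periodic orbits, unless these are the multipliers of its linear model. Equivalently, it is determined by its SRB measure, unless that measure has maximal entropy. The exception is sharp. The dimension is arbitrary, and no bunching, genericity or closeness to an automorphism is assumed. On the $2$-torus this shows that, apart from the exception, half of the invariants of de la Llave, Marco and Moriy\'on are redundant. We also prove Jacobian rigidity for all dissipative codimension one Anosov diffeomorphisms, and we decide which codimension one Anosov flows of dimension at least four with a cross-section are determined by their periods. Finally, a transitive $3$-dimensional Anosov flow is determined up to smooth orbit equivalence by its unstable multipliers, unless its weak stable foliation is smooth.
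\end{abstract}

\maketitle
\tableofcontents

\section{Overview}

A diffeomorphism $f$ of a closed connected manifold $M$ is \emph{Anosov} if $TM$ is the sum of a uniformly contracted invariant bundle $E^s$ and a uniformly expanded invariant bundle $E^u$. For an Anosov flow one adds the direction of the generator. All diffeomorphisms and flows in this paper are $C^\infty$, and ``smooth'' means $C^\infty$.

We say that the system has \emph{codimension one} if $\dim E^u=1$. Up to inversion, this covers all Anosov diffeomorphisms in dimensions two and three. By the Franks--Newhouse theorem~\cite{Fr,Ne}, a codimension one Anosov diffeomorphism is topologically conjugate to an automorphism $L$ of the torus $\T^d$, $d=\dim M$. We denote by $\lambda$ the expanding eigenvalue of $L$.

Let $h$ be a topological conjugacy between two such diffeomorphisms $f$ and $g$. If $h$ is smooth, then corresponding periodic orbits have the same eigenvalues. For $d=2$ the converse is the classical theorem of de la Llave, Marco and Moriy\'on~\cite{MM,dlL87,dlL92}. In its proof the unstable eigenvalues give smoothness along unstable leaves, and the stable eigenvalues give smoothness along stable leaves. In low regularity these two families of invariants are independent: Cawley~\cite{Ca} showed that they can be prescribed separately in the class $C^{1+\text{H\"older}}$.

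We show that for smooth systems the first family determines the second, in every dimension. For a point $p$ of period $n$, let
$$\lambda_f(p)=\|Df^n|_{E^u(p)}\|$$
be its \emph{unstable multiplier}. We call the unstable multipliers \emph{constant} if $\lambda_f(p)=|\lambda|^n$ for all such $p$.

\begin{theoalph}\label{A}
Let $f\colon M\to M$ and $g\colon N\to N$ be codimension one Anosov diffeomorphisms, and let $h$ be a homeomorphism with $h\circ f=g\circ h$. Assume that
$$\lambda_f(p)=\lambda_g(h(p))\quad\text{for every periodic point } p.$$
If the unstable multipliers of $f$ are not constant, then $h$ is a $C^\infty$ diffeomorphism.
\end{theoalph}

Thus one number per periodic orbit determines the whole smooth structure, including the $d-1$ stable eigenvalues. The exception is exact: the conclusion fails for \emph{every} $f$ with constant unstable multipliers (Section~\ref{s:ex}). The theorem can be restated in terms of measures.

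\begin{coralph}\label{B}
Suppose that a conjugacy between codimension one Anosov diffeomorphisms sends the SRB measure to the SRB measure. Then either it is smooth, or these are the measures of maximal entropy.
\end{coralph}

A system is \emph{conservative} if it preserves a smooth measure, and \emph{dissipative} otherwise. Gogolev, Leguil and Rodriguez Hertz~\cite[Corollary B]{GLRH} proved that a dissipative Anosov diffeomorphism of $\T^2$ is determined by its Jacobians at periodic points. This holds in every dimension.

\begin{theoalph}\label{C}
Let $f$ and $g$ be codimension one Anosov diffeomorphisms conjugate by $h$, with $f$ dissipative. If $|\det Df^n(p)|=|\det Dg^n(h(p))|$ whenever $f^n(p)=p$, then $h$ is a $C^\infty$ diffeomorphism.
\end{theoalph}

The main subject of~\cite{GLRH} is the regularity of time-preserving conjugacies of $3$-dimensional flows. In higher dimension we obtain the following trichotomy.

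\begin{theoalph}\label{D}
Let $X^t$ be a codimension one Anosov flow on a manifold of dimension at least $4$, and assume that it has a global cross-section. Let $\Phi$ be a homeomorphism conjugating $X^t$ to an Anosov flow $Y^t$. Then at least one of the following holds:
\begin{enumerate}
\item $\Phi$ is a $C^\infty$ diffeomorphism;
\item both flows are constant roof suspensions;
\item the strong unstable foliations of both flows are $C^\infty$.
\end{enumerate}
\end{theoalph}

A flow as in (2) or (3) always admits non-smooth conjugacies to other Anosov flows, so Theorem~\ref{D} characterizes the rigid flows in this class. Finally, Theorem~\ref{A} has a counterpart for all transitive flows in dimension three.

\begin{theoalph}\label{E}
Let $X^t$ and $Y^t$ be transitive Anosov flows on closed $3$-manifolds, related by an orbit equivalence which preserves the direction of time. Assume that corresponding periodic orbits have the same unstable multiplier. Then either the flows are $C^\infty$ orbit equivalent, or the weak stable foliations of both flows are $C^\infty$.
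\end{theoalph}

By work of Ghys~\cite{Gh} and Barbot~\cite{Ba}, the second alternative forces the flows to be orbit equivalent to algebraic ones. In particular, it never occurs on a hyperbolic $3$-manifold.

\section{Detailed statements of results}

\subsection{The rigidity problem in higher dimension and prior results}

De la Llave~\cite{dlL92} showed that on $\T^4$ even the full collection of periodic eigenvalues need not determine the smooth conjugacy class. Positive results in dimension at least three use all the eigenvalues, together with additional structure such as a dominated splitting or conformality; see~\cite{GG,KS,GKS}.

The closest earlier work is that of Gogolev and Rodriguez Hertz~\cite{GRHd,GRHf}. They observed that periodic cycle functionals, or temporal distance functions, are preserved by the conjugacy. When these functions are $C^1$ along stable leaves, they can serve as coordinates. This gave rigidity from stable and unstable Jacobians for codimension one diffeomorphisms under bunching assumptions, and rigidity from periods for an open and dense set of conservative codimension one flows. Without bunching, temporal functions are in general only H\"older.

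In dimension three, the conservative case is settled in~\cite{GRH3}. The dissipative case is treated in~\cite{GLRH}, where the lack of regularity is overcome by reading eigenvalues from asymptotics at a periodic orbit. Gogolev and Leguil~\cite{GL} carried that method to a neighborhood of de la Llave's examples. We borrow two ideas from these papers: the use of temporal functions as matching functions, and the comparison of their asymptotics at a periodic point.

Theorems~\ref{A} and~\ref{C} give the following answer to the rigidity problem for Jacobian data.

\begin{corollary}\label{c:both}
Let $h$ conjugate codimension one Anosov diffeomorphisms $f$ and $g$, and assume that the stable and the unstable Jacobians match at periodic points. Then $h$ is smooth, unless $f$ preserves a smooth measure of maximal entropy.
\end{corollary}

We also record the conservative case of Theorem~\ref{D}, along with the higher dimensional form of~\cite[Theorem A]{GLRH}.

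\begin{addendum}\label{a:jac}
In Theorem~\ref{D}, assume that the Jacobians match at periodic orbits; this holds if both flows are conservative. Then $\Phi$ is smooth, unless both flows are conservative constant roof suspensions.
\end{addendum}

\subsection{Main technical results}

We say that a continuous map is \emph{uniformly smooth along} a foliation if its restrictions to the unit discs in the leaves are bounded in $C^k$ for every $k$.

\begin{definition}
A function $\varphi\colon M\to\R$ is \emph{$f$-admissible} if it is Lipschitz and uniformly smooth along the stable foliation of $f$.
\end{definition}

Smooth functions are admissible. In codimension one $E^s$ is $C^1$, so the logarithm of the stable Jacobian $J^sf$ is admissible too. The logarithm of the unstable Jacobian $J^uf$ is cohomologous to the admissible function $\log|\det Df|-\log J^sf$.

\begin{theoalph}\label{F}
Let $h$ conjugate codimension one Anosov diffeomorphisms $f$ and $g$, and let $d\ge3$. Let $\varphi$ be $f$-admissible and $\psi$ be $g$-admissible, with
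$$\sum_{j=0}^{n-1}\varphi(f^j(p))=\sum_{j=0}^{n-1}\psi(g^j(h(p)))\quad\text{whenever } f^n(p)=p.$$
If $\varphi$ is not cohomologous to a constant, then $h$ and $h^{-1}$ are uniformly smooth along the stable foliations.
\end{theoalph}

\begin{theoalph}\label{G}
Let $h$ conjugate codimension one Anosov diffeomorphisms $f$ and $g$, and let $d\ge2$. Assume that $h$ and $h^{-1}$ are uniformly smooth along the stable foliations. Then either $h$ is a $C^\infty$ diffeomorphism, or the unstable foliations of $f$ and $g$ are both $C^\infty$.
\end{theoalph}

The proof of Theorem~\ref{F} has three steps.
\begin{enumerate}
\item The temporal functions of $\varphi$ separate points on each stable leaf.
\item These functions are uniform limits of smooth functions whose top order minors are dominated by an integrable function. A degree argument then shows that their formal differentials span the cotangent space on a set of positive measure, and hence at a well chosen periodic point. This replaces the bunching assumption.
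\item Near that periodic point, the temporal functions are exponentially close to polynomials of bounded degree for both smooth structures. This forces the conjugacy to match enough polynomials exactly.
\end{enumerate}

\subsection{The Teichm\"uller space of smooth conjugacy classes}

Cawley~\cite{Ca} identified the Teichm\"uller space of $C^{1+\text{H\"older}}$ Anosov diffeomorphisms of $\T^2$ with a product of two infinite dimensional spaces, which record the unstable and the stable data. Gu and Shi~\cite{GS} obtained a version for $3$-dimensional flows. It is shown in~\cite{GLRH} that some points of Cawley's space have no $C^3$ representative.

Theorem~\ref{A} describes the position of the smooth points. Over each non-constant unstable datum there is \emph{at most one} point with a $C^\infty$ representative. So, away from one fiber, the smooth Teichm\"uller space is a graph over a subset of the first factor.

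\subsection{Further questions}

Our proof uses codimension one in an essential way, and it leaves the following questions open.

\begin{question}
Does Corollary~\ref{B} hold in any codimension, provided that all powers of the linear part are irreducible?
\end{question}

\begin{question}
Can case (3) of Theorem~\ref{D} occur outside of case (2)?
\end{question}

\begin{question}
Does Theorem~\ref{D} hold for codimension one flows without a cross-section, such as those constructed in~\cite{FMP}?
\end{question}

\begin{question}
By Cawley's theorem, Theorem~\ref{A} fails in the class $C^{1+\text{H\"older}}$. What is the critical regularity?
\end{question}

\subsection{Structure of the paper}

Section~\ref{s:back} collects classical facts and shows that smoothness on one piece of a stable leaf spreads to all leaves. Section~\ref{s:temp} introduces temporal functions and expands them in a series. Section~\ref{s:nondeg} finds a periodic point at which they are non-degenerate, and Section~\ref{s:poly} proves Theorem~\ref{F}. Section~\ref{s:dich} proves Theorem~\ref{G} and its variants for flows. The remaining results are deduced in Section~\ref{s:main}, and Section~\ref{s:ex} contains examples.

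\section{Background knowledge on regularity along invariant foliations}\label{s:back}

\subsection{Notation and classical results}

We write $\W^s,\W^u$ for the stable and unstable foliations, and $\W^{cs},\W^{cu}$ for the weak foliations of a flow. The unit disc about $x$ in its stable leaf is $\W^s_1(x)$; the metric is scaled so that these discs are small. The differential along stable leaves is $d^s$. If a function is uniformly smooth along $\W^s$, then its leafwise derivatives are continuous on $M$.

We fix $\chi>0$ such that $\|Df^n|_{E^s}\|$ and $\|Df^{-n}|_{E^u}\|$ are $O(e^{-\chi n})$, and the same for $g$. Each higher derivative of $f^n$ along stable leaves is then $O(e^{-\chi n})$ as well. We will use the following facts; general references are~\cite{Bo,KH}.

\begin{enumerate}
\item[(S1)] Conjugacies between Anosov diffeomorphisms are bi-H\"older, and the invariant bundles are H\"older. If $\dim E^u=1$, then $E^s$ and $\W^s$ are $C^1$~\cite{HP}. In particular, stable holonomies of bounded length change the length of unstable arcs by a bounded factor. For codimension one flows the same holds for $\W^{cs}$.
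\item[(S2)] Over a transitive Anosov diffeomorphism, H\"older functions with the same sums over all periodic orbits are cohomologous~\cite{Li}. Two H\"older functions have the same equilibrium state if and only if their difference is cohomologous to a constant.
\item[(S3)] A map which is uniformly smooth along each of two complementary continuous foliations with uniformly smooth leaves is smooth~\cite{Jo}.
\item[(S4)] If $\dim E^u=1$ and the unstable multipliers match, then $h$ and $h^{-1}$ are uniformly smooth along the unstable foliations~\cite{dlL92}. Indeed, $h$ then matches the unstable conditionals of the SRB measures, which have smooth positive densities. The same holds for an orbit equivalence of transitive $3$-dimensional flows, read on smooth local sections; see~\cite[Appendix A]{GLRH}.
\item[(S5)] The SRB measure $m^+$ is the equilibrium state of $-\log J^uf$, which has zero pressure. Let $m^-$ be the SRB measure of $f^{-1}$. It has full support, its entropy is $-\int\log J^sf\,dm^-$, and the backward orbit of Lebesgue almost every point equidistributes to it. Every invariant measure $m$ has entropy at most $\int\log J^uf\,dm$.
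\item[(S6)] Near its fixed point, a smooth contraction has smooth \emph{normal coordinates} in which all of its positive iterates are polynomials of uniformly bounded degree~\cite{St,GK}.
\end{enumerate}

We will also use interpolation in the following form. If $u$ ranges over a family of functions on a disc which is bounded in every $C^k$, then for all $k$ and $\eps>0$
\begin{equation}\label{e:interp}
\|u\|_{C^k}\le C_{k,\eps}\|u\|_{C^0}^{1-\eps}.
\end{equation}

\subsection{Propagation of smoothness}

\begin{lemma}\label{l:prop}
Let $f$ be a transitive Anosov diffeomorphism, let $A\colon Z\to Z$ be a smooth map of a closed manifold, and let $\kappa\colon M\to Z$ be a H\"older map with $\kappa=A\circ\kappa\circ f$. If $\kappa$ is smooth on a non-empty open subset $O$ of a stable leaf, then it is uniformly smooth along $\W^s$.
\end{lemma}

\begin{proof}
Embed $Z$ in a Euclidean space, and extend $A$ to a neighborhood by a retraction. Choose $C_1$ with $\|DA^n\|\le Ce^{C_1n}$ on $Z$. Let $\beta\in(0,1)$ be a H\"older exponent of $\kappa$. Fix $k>C_1/\chi$, and put
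$$a(x)=1+\|\kappa\|_{C^k(\W^s_1(x))}\in[1,\infty].$$
For large $n$ we have $f^n(\W^s_1(x))\subset\W^s_1(f^nx)$. Suppose that $\kappa$ is smooth on the latter disc, with $a(f^nx)<\infty$, and differentiate $\kappa=A^n\circ\kappa\circ f^n$ up to $k$ times along the leaf.

The only term containing $D^k\kappa$ is bounded by $C_ke^{(C_1-k\chi)n}a(f^nx)$. Every other term is bounded by a constant $C_{k,n}$ times a product $\prod_{i=1}^l\|D^{k_i}\kappa\|$, where $1\le k_i<k$ and $\sum k_i\le k$. Interpolation between $C^\beta$ and $C^k$ bounds such a product by
$$C\,a(f^nx)^{\gamma},\qquad \gamma=\frac{\sum k_i-l\beta}{k-\beta}<1.$$
Therefore, for a suitable $n$ and $C'$,
\begin{equation}\label{e:LY}
a(x)\le\tfrac12\,a(f^nx)+C'.
\end{equation}

Let $O'$ be a disc with closure in $O$. There is $j_0$ such that $\W^s_1(x)\subset f^{-j}(O)$ for all $j\ge j_0$ and $x\in f^{-j}(\overline{O'})$. Then $a$ is bounded on $f^{-j}(O')$ for $j_0\le j<j_0+n$. By~\eqref{e:LY}, it is bounded on $\bigcup_{j\ge j_0}f^{-j}(O')$, which is dense in $M$. By the Arzel\`a--Ascoli theorem, $\kappa$ is uniformly $C^{k-1}$ along all stable leaves. As $k$ is arbitrarily large, the lemma follows.
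\end{proof}

\begin{remark}\label{r:flow}
The proof applies to a transitive Anosov flow $X^t$, if $\kappa=A^t\circ\kappa\circ X^t$ for a smooth flow $A^t$ on $Z$. One uses~\eqref{e:LY} for a large time, and the dense set $\bigcup_{t\ge t_0}X^{-t}(O')$. The equivariance then makes $\kappa$ uniformly smooth along $\W^{cs}$.
\end{remark}

\section{An expansion for temporal functions}\label{s:temp}

In this section $f$ has codimension one. We fix a conjugacy $h_f\colon M\to\T^d$ to $L$, and a vector $e\ne0$ with $Le=\lambda e$.

\subsection{Definition}

The formula $H^t(x)=h_f^{-1}(h_f(x)+te)$ defines a continuous flow on $M$. Its orbits are the unstable leaves, it permutes the stable leaves, and $f\circ H^t=H^{\lambda t}\circ f$. For a H\"older function $\varphi$ and points $x,x'$ on the same stable leaf, put
$$\Delta_t(x,x')=\sum_{n\in\Z}\Big(\varphi(f^nH^tx')-\varphi(f^nx')-\varphi(f^nH^tx)+\varphi(f^nx)\Big).$$
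The series converges exponentially fast in both directions. It is the periodic cycle functional~\cite{KK} of the quadrilateral with corners $x$, $x'$, $H^tx'$, $H^tx$.

Since $\Delta_t(x,x'')=\Delta_t(x,x')+\Delta_t(x',x'')$, we regard $\Delta_t$ as a continuous function on each stable leaf, defined up to an additive constant. We call it a \emph{temporal function}. It depends only on the cohomology class of $\varphi$, and
\begin{equation}\label{e:cocycle}
\Delta_{\lambda t}\circ f=\Delta_t,\qquad \Delta_{t+t'}=\Delta_t+\Delta_{t'}\circ H^t.
\end{equation}

In the setting of Theorem~\ref{F} we use $h_f\circ h^{-1}$ as the conjugacy from $g$ to $L$. By (S2), the temporal functions $\Delta^g_t$ of $\psi$ then satisfy
\begin{equation}\label{e:match}
\Delta^g_t\circ h=\Delta_t.
\end{equation}

\subsection{Separation of points}

The next lemma rests on the Fourier description of coboundaries, which goes back to Livshits~\cite{Li}.

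\begin{lemma}\label{l:sep}
If $\varphi$ is not cohomologous to a constant, then the functions $\Delta_t$, $t\in\R$, separate the points of every stable leaf.
\end{lemma}

\begin{proof}
We may assume that $f=L$, and that the H\"older function $\varphi$ has zero mean. Each factor over $\Z$ of the characteristic polynomial of $L$ has a root outside the unit circle, so this polynomial is irreducible. Hence no $k\in\Z^d\setminus\{0\}$ is orthogonal to a non-zero $L$-invariant subspace, and the lines parallel to $e$ are dense.

Suppose that $v\ne0$ is a stable vector and that $\Delta_t(z_0,z_0+v)=0$ for all $t$. By~\eqref{e:cocycle}, the same holds with $z_0$ replaced by any point of $z_0+\R e$. By continuity, $\Delta_t(z,z+v)=0$ for all $z\in\T^d$ and all $t$. For $k\neq0$, the $k$-th Fourier coefficient of this function of $z$ is
$$\big(e^{2\pi i\,k\cdot v}-1\big)\big(e^{2\pi i\,t\,k\cdot e}-1\big)\,c(k),\qquad c(k)=\sum_{n\in\Z}\widehat{\varphi\circ L^n}(k).$$
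The last series converges absolutely, because $\varphi$ is H\"older. Since $k\cdot e\ne0$, we get $c(k)=0$ whenever $k\cdot v\notin\Z$.

The function $c$ is invariant under the transpose $L^{\top}$. For any $k\ne0$, the numbers $(L^{\top})^nk\cdot v=k\cdot L^nv$ tend to zero as $n\to+\infty$. They do not all vanish for large $n$, since $k$ is not orthogonal to the invariant subspace spanned by the vectors $L^nv$. So one of them is not an integer, and $c(k)=0$.

It follows that the functional $u\mapsto\sum_{n\in\Z}\int u\cdot\varphi\circ L^n$ vanishes on trigonometric polynomials. By exponential mixing, it is continuous in every H\"older norm. Approximating $\varphi$ by its Fej\'er means, in a H\"older norm of smaller exponent, we see that it vanishes at $u=\varphi$. Thus the asymptotic variance of $\varphi$ is zero, and $\varphi$ is a coboundary~\cite[Proposition 4.12]{PP}. This is a contradiction.
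\end{proof}

\subsection{The expansion}

Put $\Lambda_n(x)=\|Df^{-n}|_{E^u(x)}\|$.

\begin{proposition}\label{p:exp}
Let $\varphi$ be $f$-admissible, and let $t\in\R$. There are functions $u_j$, $j\ge0$, and $r_n$, for $n$ large, such that on each stable leaf, modulo constants,
\begin{equation}\label{e:exp}
\Delta_t=\sum_{j=0}^{n-1}u_j\circ f^{-j}+r_n\circ f^{-n}.
\end{equation}
The $u_j$ are smooth on the leaves, and the forms $d^su_j$ are continuous on $M$. For all $x\in M$, $k\ge0$ and $\eps>0$,
\begin{equation}\label{e:bounds}
\|d^su_j\|_{C^k(\W^s_1(f^{-j}x))}\le C_{k,\eps}\,\Lambda_j(x)^{1-\eps},\qquad
\|r_n\|_{C^0(\W^s_1(f^{-n}x))}\le C\Lambda_n(x).
\end{equation}
The constants may depend on $t$, but not on $x$, $j$ or $n$.
\end{proposition}

\begin{proof}
Fix a smooth line field transverse to $E^s$. For small $|\tau|$, let $G^\tau x$ be the point where its short integral curve through $x$ meets the local stable manifold of $H^\tau x$. The maps $G^\tau$ send stable leaves to stable leaves, and they are uniformly smooth along $\W^s$, with bounds independent of $\tau$. If $\delta_\tau(x)$ denotes the length of the unstable arc from $x$ to $H^\tau x$, then the stable distance from $G^\tau x$ to $H^\tau x$ is at most $C\delta_\tau(x)$.

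Define $F_\tau$ on each stable leaf, up to a constant, by
$$F_\tau(x')-F_\tau(x)=\sum_{n\ge0}\Big(\varphi(f^nG^\tau x')-\varphi(f^nx')-\varphi(f^nG^\tau x)+\varphi(f^nx)\Big).$$
The series of leafwise derivatives of any order converge exponentially fast. Hence $d^sF_\tau$ is continuous on $M$ and uniformly smooth along $\W^s$, with bounds independent of $\tau$. Comparing the two series, we find $\Delta_\tau=F_\tau+R_\tau$, where
$$R_\tau(x)=\sum_{n\ge0}\big(\varphi(f^nH^\tau x)-\varphi(f^nG^\tau x)\big)+\sum_{n<0}\big(\varphi(f^nH^\tau x)-\varphi(f^nx)\big).$$
Since $\varphi$ is Lipschitz, $|R_\tau|\le C\delta_\tau$.

Let $t_j=\lambda^{-j}t$, and choose $j_0\ge1$ so that $|t_{j_0}|$ is small. Put
$$u_0=F_{t_{j_0}}\circ f^{-j_0},\qquad u_j=0\ \ (0<j<j_0),\qquad u_j=R_{t_j}-R_{t_{j+1}}\circ f^{-1}\ \ (j\ge j_0),$$
and $r_n=R_{t_n}$. By~\eqref{e:cocycle} we have $\Delta_t=\Delta_{t_{j_0}}\circ f^{-j_0}$, and~\eqref{e:exp} follows by telescoping.

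Bounded distortion gives $\delta_{t_j}(f^{-j}x)\le C\Lambda_j(x)$. By (S1), the same bound holds on all of $\W^s_1(f^{-j}x)$. This proves the estimate for $r_n$. It also shows that $|u_j|\le C\Lambda_j(x)$ on that disc for $j\ge j_0$.

On the other hand, $\Delta_{t_j}=\Delta_{t_{j+1}}\circ f^{-1}$ implies that $u_j=F_{t_{j+1}}\circ f^{-1}-F_{t_j}$ modulo constants. So the $u_j$, $j\ge j_0$, are bounded in every $C^k$ on unit stable discs, and~\eqref{e:interp} gives the estimate for $d^su_j$.
\end{proof}

\section{Non-degeneracy at a periodic point}\label{s:nondeg}

In this section and the next we work under the hypotheses of Theorem~\ref{F}. Thus $\ell=\dim E^s=d-1\ge2$. Put
$$J_n(x)=\big|\det Df^{-n}|_{E^s(x)}\big|,\qquad \Lambda^g_n(x)=\|Dg^{-n}|_{E^u(h(x))}\|,\qquad \Lambda^*_n=\max(\Lambda_n,\Lambda^g_n).$$
We fix $\eps\in(0,\frac12)$ so small that $\Lambda_n^{-\eps}\le e^{\chi n/8}$ for all $n\ge0$. For $t\in\R$ and the functions $u_j$ of Proposition~\ref{p:exp}, set
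$$\alpha_{t,n}=\sum_{j=0}^{n-1}d^s(u_j\circ f^{-j}).$$

\subsection{Good points}

We call a point $x$ \emph{$K$-good} if $J_n(x)\Lambda^*_n(x)\le Ke^{\chi n/4}$ for all $n\ge0$, and \emph{good} if this holds for some $K$. Every singular value of $Df^{-n}|_{E^s}$ is at least $C^{-1}e^{\chi n}$, and there are at least two of them. Hence $\|Df^{-n}|_{E^s}\|\le Ce^{-\chi n}J_n$. At a $K$-good point this gives
\begin{equation}\label{e:gap}
\|Df^{-n}|_{E^s(x)}\|\cdot\Lambda^*_n(x)^{1-\eps}\le CKe^{-\chi n/2}.
\end{equation}
By~\eqref{e:bounds} and~\eqref{e:gap}, the forms $\alpha_{t,n}$ converge uniformly on the set of $K$-good points. Their limit $\alpha_t$ is continuous on this set.

Let $\mathcal G$ be the set of points whose backward orbit equidistributes to $m^-$. It has full Lebesgue measure. Let $\mathfrak h$ be the entropy of $m^-$, which is also the entropy of $h_*m^-$ for $g$. By (S5), applied to both $f$ and $g$, every $x\in\mathcal G$ satisfies
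$$\lim\tfrac1n\log J_n(x)=\mathfrak h,\qquad \lim\tfrac1n\log\Lambda_n(x)\le-\mathfrak h,\qquad \lim\tfrac1n\log\Lambda^g_n(x)\le-\mathfrak h.$$
Therefore
\begin{equation}\label{e:subexp}
\limsup_{n\to\infty}\tfrac1n\log\big(J_n(x)\Lambda_n^*(x)\big)\le0,\qquad x\in\mathcal G.
\end{equation}
In particular, all points of $\mathcal G$ are good.

\subsection{A degree argument}

\begin{lemma}\label{l:minors}
There is a function $\Theta\in L^1(M)$ with the following property. For any $t_1,\dots,t_\ell\in\R$ there is $C$ such that
$$|\alpha_{t_1,n}\wedge\dots\wedge\alpha_{t_\ell,n}|\le C\Theta\quad\text{for all } n.$$
\end{lemma}

\begin{proof}
Let $u^i_j$ be the functions associated with $t_i$. The wedge product is a sum of terms
$$\omega=d^s(u^1_{j_1}\circ f^{-j_1})\wedge\dots\wedge d^s(u^\ell_{j_\ell}\circ f^{-j_\ell}).$$
Let $m=\max_ij_i$. Then $\omega$ is the pullback by $f^{-m}$ of the wedge product of the forms $d^s(u^i_{j_i}\circ f^{m-j_i})$. By~\eqref{e:bounds}, the $i$-th of these forms has norm at most
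$$Ce^{-\chi(m-j_i)}\Lambda_{j_i}(x)^{1-\eps}\le Ce^{-\chi m/2}$$
at the point $f^{-m}x$. For an index with $j_i=m$ we use the bound $C\Lambda_m(x)^{1-\eps}$ instead. As $\ell\ge2$,
$$|\omega(x)|\le CJ_m(x)\Lambda_m(x)^{1-\eps}e^{-\chi m/2}\le Ce^{-\chi m/4}\,|\det Df^{-m}(x)|.$$
There are at most $(m+1)^\ell$ terms with a given $m$. So we can take
$$\Theta=\sum_{m\ge0}(m+1)^\ell e^{-\chi m/4}\,|\det Df^{-m}|.$$
This function is integrable because $\int_M|\det Df^{-m}|=\operatorname{vol}(M)$ for all $m$.
\end{proof}

\begin{lemma}\label{l:degree}
There exist $z\in\mathcal G$ and $t_1,\dots,t_\ell\in\R$ such that $\alpha_{t_1}(z),\dots,\alpha_{t_\ell}(z)$ are linearly independent.
\end{lemma}

\begin{proof}
The foliation $\W^s$ is $C^1$. By Fubini's theorem, there is a closed disc $B$ in a stable leaf such that $\Theta$ is integrable on $B$ and almost every point of $B$ is in $\mathcal G$. We identify $B$ smoothly with the unit ball of $\R^\ell$, and we normalize the functions $\Delta_t$ to vanish at its center.

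By Lemma~\ref{l:sep} and the Stone--Weierstrass theorem, there are $t_1,\dots,t_q$ and a polynomial map $P\colon\R^q\to\R^\ell$ such that
$$|P\circ\Psi-\mathrm{id}|<\tfrac14\ \text{ on } B,\qquad\text{where } \Psi=(\Delta_{t_1},\dots,\Delta_{t_q}).$$
Let $\Psi_n\colon B\to\R^q$ be obtained by dropping the remainders in~\eqref{e:exp} and normalizing at the center. It is a smooth map with differential $(\alpha_{t_1,n},\dots,\alpha_{t_q,n})$, and $\Psi_n\to\Psi$ uniformly. For large $n$ we have $|P\circ\Psi_n-\mathrm{id}|<\frac12$. By Brouwer's theorem, $P\circ\Psi_n(B)$ contains the ball of radius $\frac12$. Hence $\int_B|\det D(P\circ\Psi_n)|$ is bounded away from zero.

The derivatives of $P$ are bounded on the images of the $\Psi_n$. The chain rule thus gives $c>0$ such that, for all large $n$,
$$\sum_{i_1<\dots<i_\ell}\int_B|\alpha_{t_{i_1},n}\wedge\dots\wedge\alpha_{t_{i_\ell},n}|\ge c.$$
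The integrands converge on $B\cap\mathcal G$, and they are dominated by Lemma~\ref{l:minors}. So one of the limits is non-zero on a subset of $B\cap\mathcal G$ of positive measure.
\end{proof}

\subsection{Closing the orbit}

\begin{proposition}\label{p:point}
There exist a good periodic point $p$ and $t_1,\dots,t_\ell\in\R$ such that $\alpha_{t_1}(p),\dots,\alpha_{t_\ell}(p)$ are linearly independent.
\end{proposition}

\begin{proof}
Take $z$ and $t_1,\dots,t_\ell$ from Lemma~\ref{l:degree}. Both $\log(J_n\Lambda_n)$ and $\log(J_n\Lambda_n^g)$ are backward Birkhoff sums of H\"older functions. By~\eqref{e:subexp}, there is $C_0\ge0$ such that at $z$ they are at most $C_0+\chi n/8$ for all $n$.

The backward orbit of $z$ is dense, so $f^{-T}z$ is arbitrarily close to $z$ for arbitrarily large $T$. The closing lemma gives a point $p=f^T(p)$ such that, for a fixed $\theta<1$,
$$d(f^{-j}p,f^{-j}z)\le C\theta^{\min(j,T-j)}\,d(z,f^{-T}z),\qquad 0\le j\le T.$$
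If $d(z,f^{-T}z)$ is small, then both Birkhoff sums at $p$ are at most $C_0+1+\chi n/8$ for $n\le T$. If moreover $\chi T/8\ge C_0+1$, then by periodicity they are at most $C_0+1+\chi n/4$ for all $n$.

Thus $z$ is a limit of $K$-good periodic points, with $K=e^{C_0+1}$, and $z$ is itself $K$-good. The forms $\alpha_{t_i}$ are continuous on the set of $K$-good points, and the proposition follows.
\end{proof}

\section{Matching of polynomials: proof of Theorem~\ref{F}}\label{s:poly}

Let $p=f^T(p)$ and $t_1,\dots,t_\ell$ be given by Proposition~\ref{p:point}. In this section $n$ is a large multiple of $T$, and $\Lambda_j$, $\Lambda_j^g$, $\Lambda^*_j$ are evaluated at $p$.

Choose normal coordinates, as in (S6), for $f^T$ on $\W^s(p)$ and for $g^T$ on $\W^s(h(p))$. Let $B\subset\W^s(p)$ be a small disc about $p$. We take it so small that $f^j(B)\subset\W^s_1(f^jp)$ for all $j\ge0$, that its iterates under $f^T$ stay in a small coordinate ball, and that the same holds for $h(B)$ and $g$.

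\subsection{Approximation by polynomials of bounded degree}

\begin{lemma}\label{l:poly}
There is a finite dimensional space $\cP_f$ of polynomials in the normal coordinates, containing the constants, with the following property. For each $t$ there are $Q_{t,n}\in\cP_f$ such that
$$\|\Delta_t\circ f^n-Q_{t,n}\|_{C^0(B)}\le C\Lambda_n^{1-\eps},\qquad dQ_{t,n}(p)=\alpha_{t,n}(p)\circ Df^n|_{E^s(p)}.$$
\end{lemma}

\begin{proof}
By Proposition~\ref{p:exp}, we have on $B$, up to a constant,
$$\Delta_t\circ f^n=\sum_{j<n}u_j\circ f^{n-j}+r_n,\qquad |r_n|\le C\Lambda_n.$$
Choose $C_1$ such that $\Lambda_j\le e^{C_1(n-j)}\Lambda_n$ for $j\le n$, and fix an integer $k>C_1/\chi$.

Write $n-j=aT+b$ with $0\le b<T$, so that $f^bp=f^{-j}p$. By~\eqref{e:bounds}, the derivatives of $u_j\circ f^b$ of orders $1,\dots,k$ are $O(\Lambda_j^{1-\eps})$ near $p$. Let $P_j$ be the Taylor polynomial of degree $k$ of this function at $p$. The set $f^{aT}(B)$ has diameter $O(e^{-\chi(n-j)})$. Therefore, on $B$,
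$$|u_j\circ f^{n-j}-P_j\circ f^{aT}|\le C\Lambda_j^{1-\eps}e^{-k\chi(n-j)}\le C\Lambda_n^{1-\eps}e^{-(k\chi-C_1)(n-j)}.$$
These errors sum to $O(\Lambda_n^{1-\eps})$. By (S6), the functions $P_j\circ f^{aT}$ are polynomials of degree bounded independently of $j$ and $n$. We take for $Q_{t,n}$ their sum, plus the constant above. Since $P_j\circ f^{aT}$ and $u_j\circ f^{n-j}$ have the same differential at $p$, the formula for $dQ_{t,n}(p)$ follows.
\end{proof}

\subsection{End of the proof}

The proof of Lemma~\ref{l:poly} uses nothing about $p$ except its periodicity. So it applies to $g$, $\psi$ and $h(p)$, and gives a finite dimensional space $\cP_g$ of polynomials on $h(B)$. Let $h^*\cP_g=\{Q\circ h: Q\in\cP_g\}\subset C^0(B)$. By~\eqref{e:match} we have $\Delta_t\circ f^n=\Delta^g_t\circ g^n\circ h$. Combining the two approximations, we obtain
\begin{equation}\label{e:close}
\operatorname{dist}_{C^0(B)}(Q_{t,n},\,h^*\cP_g)\le C(\Lambda_n^*)^{1-\eps}.
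\end{equation}

Consider the space of \emph{matching polynomials} $\mathcal V=\cP_f\cap h^*\cP_g$. We claim that their differentials at $p$ span the dual of $E^s(p)$.

Otherwise, there is a unit vector $v\in E^s(p)$ with $dQ(p)v=0$ for all $Q\in\mathcal V$. The distance to $h^*\cP_g$ is a seminorm on the finite dimensional space $\cP_f$, and its kernel is exactly $\mathcal V$. Hence
$$|dQ(p)v|\le C\operatorname{dist}_{C^0(B)}(Q,\,h^*\cP_g)\quad\text{for all } Q\in\cP_f.$$
Applying this to $Q_{t_i,n}$ and using~\eqref{e:close}, we get
$$|\alpha_{t_i,n}(p)(Df^nv)|\le C(\Lambda_n^*)^{1-\eps},\qquad i=1,\dots,\ell.$$
The covectors $\alpha_{t_i,n}(p)$ converge to a basis. So for large $n$
$$\|Df^{-n}|_{E^s(p)}\|^{-1}\le|Df^nv|\le C(\Lambda_n^*)^{1-\eps}.$$
This contradicts~\eqref{e:gap}, and the claim is proved.

Consequently there are polynomial maps $Q$ and $Q'$, with values in $\R^\ell$, such that $Q=Q'\circ h$ on $B$ and $Q$ is a local diffeomorphism at $p$. Then $h^{-1}=Q^{-1}\circ Q'$ is smooth on a neighborhood of $h(p)$ in its stable leaf. Since $h^{-1}=f^{-1}\circ h^{-1}\circ g$, Lemma~\ref{l:prop} shows that $h^{-1}$ is uniformly smooth along the stable foliation of $g$. The hypotheses are symmetric in $f$ and $g$, so $h$ is uniformly smooth along the stable foliation of $f$. This proves Theorem~\ref{F}.\qed

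\section{A dichotomy: smoothness of a foliation or matching of multipliers}\label{s:dich}

Once the conjugacy is smooth along stable leaves, it matches the unstable holonomies. A holonomy of length $\delta$ is always $O(\delta)$-close to a smooth map. The next lemma shows that a better approximation forces the unstable bundle to be smooth.

\begin{lemma}\label{l:local}
Let $D\subset\R^\ell$ be a ball. Consider a foliation by curves near $\overline D\times\{0\}\subset\R^\ell\times\R$, tangent to a H\"older vector field $(\sigma,1)$. Let $w_n$ be functions near $\overline D$, bounded in every $C^k$, with
$$C^{-1}\rho^n\le|w_n|\le C\rho^n,\qquad \rho\in(0,1).$$
Let $\mathrm{Hol}_n(\xi)\in\R^\ell$ be the first coordinate of the point where the leaf through $(\xi,0)$ meets the graph of $w_n$. Assume that there are maps $G_n\colon D\to\R^\ell$, bounded in every $C^k$, with $|\mathrm{Hol}_n-G_n|\le C\rho_1^n$ for some $\rho_1<\rho$. Then $\sigma(\cdot,0)$ is smooth on $D$.
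\end{lemma}

\begin{proof}
By~\eqref{e:interp} we have $\|Dw_n\|\le C\rho^{n/2}$. Since $\sigma$ is H\"older, there is $\beta>0$ with
$$\mathrm{Hol}_n(\xi)=\xi+w_n(\xi)\,\sigma(\xi,0)+O(\rho^{(1+\beta)n}).$$
Hence the smooth maps $\sigma_n=(G_n-\mathrm{id})/w_n$ converge to $\sigma(\cdot,0)$ exponentially fast in $C^0$.

Both $G_n-\mathrm{id}$ and $w_n$ are $O(\rho^n)$ and are bounded in every $C^k$. By~\eqref{e:interp}, the $C^k$ norms of $\rho^{-n}(G_n-\mathrm{id})$ and $\rho^{-n}w_n$ grow subexponentially in $n$, for each $k$. As $|\rho^{-n}w_n|\ge C^{-1}$, the same is true of $\sigma_n$. Therefore
$$\|\sigma_{n+1}-\sigma_n\|_{C^k}\le C\,\|\sigma_{n+1}-\sigma_n\|_{C^0}^{1/2}\,\|\sigma_{n+1}-\sigma_n\|_{C^{2k}}^{1/2}$$
is summable, and $\sigma_n$ converges in every $C^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{G}]
If all unstable multipliers match, then $h$ and $h^{-1}$ are smooth by (S4) and (S3). Otherwise, after exchanging $f$ and $g$ if needed, there is a point $q$ of period $T$ with $\lambda_f(q)<\lambda_g(h(q))$.

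Take smooth coordinates near $q$ in which the local stable manifold $S$ of $q$ is horizontal. Fix $y\ne q$ on the local unstable manifold of $q$, and let $S_n$ be the local stable manifold of $f^{-nT}y$. It is the graph of a function $w_n$. By (S1), these functions satisfy the bounds of Lemma~\ref{l:local} with $\rho=\lambda_f(q)^{-1}$.

The unstable holonomy of $g$ from $h(S)$ to $h(S_n)$ moves points by $O(\rho_1^n)$, where $\rho_1=\lambda_g(h(q))^{-1}<\rho$. So it is $O(\rho_1^n)$-close, along $h(S_n)$, to the holonomy of a fixed smooth line field transverse to the stable bundle of $g$. Conjugate the latter holonomy by $h$. Since $h$ and $h^{-1}$ are uniformly smooth along stable leaves, we obtain maps $G_n$ as in Lemma~\ref{l:local}. Hence the unstable bundle $E^u$ of $f$ is smooth on an open subset of $\W^s(q)$.

Now apply Lemma~\ref{l:prop} to $\kappa=E^u$, with $Z$ the projectivized tangent bundle and $A$ induced by $Df^{-1}$. It shows that $E^u$ is uniformly smooth along $\W^s$. It is always uniformly smooth along $\W^u$, so it is smooth by (S3).

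Finally, let $\pi$ be a local projection onto a stable leaf along the unstable foliation of $f$. Then $h\circ\pi\circ h^{-1}$ is constant along the unstable leaves of $g$, and it is a uniformly smooth local diffeomorphism on each stable leaf. By (S3) it is a smooth submersion. So the unstable foliation of $g$ is smooth too.
\end{proof}

The same argument gives two statements for flows.

\begin{addendum}\label{a:flows}
Let $X^t$ and $Y^t$ be transitive codimension one Anosov flows, and let $\Phi$ be an orbit equivalence preserving the direction of time. Assume that the unstable multipliers differ at some pair of corresponding periodic orbits.
\begin{enumerate}
\item[(a)] If $\Phi$ is a conjugacy, and $\Phi^{\pm1}$ are uniformly smooth along the weak stable foliations, then both strong unstable foliations are $C^\infty$.
\item[(b)] If the maps induced by $\Phi^{\pm1}$ between smooth local sections are uniformly smooth along the traces of the weak stable foliations, then both weak unstable foliations are $C^\infty$.
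\end{enumerate}
\end{addendum}

\begin{proof}
Let $X^t$ be the flow with the smaller multiplier, at a point $q$ of period $T$.

(a) Take for $S$ and $S_n$ the local weak stable manifolds of $q$ and $X^{-nT}y$, and for the curves the strong unstable leaves. These objects are matched by $\Phi$. As above, Lemma~\ref{l:local} shows that $E^u$ is smooth on an open subset of $\W^{cs}(q)$. By Remark~\ref{r:flow} and (S3), it is smooth everywhere. The last paragraph of the previous proof, with weak stable leaves in place of stable leaves, transfers this to $Y^t$.

(b) Apply Lemma~\ref{l:local}, as in the proof of Theorem~\ref{G}, to the return maps of local sections through $q$ and $\Phi(q)$. The weak unstable bundle of $X^t$ is then smooth on an open subset of $\W^{cs}(q)$. Remark~\ref{r:flow}, with $Z$ the bundle of $2$-planes, and (S3) show that it is smooth everywhere. The transfer to $Y^t$ is done on local sections.
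\end{proof}

\section{Proofs of main results: matching of eigendata}\label{s:main}

We will use the following observation repeatedly. If $h^{\pm1}$ are smooth along stable leaves, then the stable Jacobians of $f$ and $g$ agree at corresponding periodic points.

\subsection{Unstable multipliers: proofs of Theorem~\ref{A} and Corollary~\ref{B}}

By (S4), $h^{\pm1}$ are uniformly smooth along unstable leaves. The function $\log J^uf$ is not cohomologous to a constant. Indeed, by (S5) such a constant would be the topological entropy $\log|\lambda|$, and the multipliers would be constant.

Let $d\ge3$. Apply Theorem~\ref{F} to the admissible functions $\log|\det Df|-\log J^sf$ and $\log|\det Dg|-\log J^sg$. It shows that $h^{\pm1}$ are uniformly smooth along stable leaves. By (S3), $h$ is a smooth diffeomorphism.

Let $d=2$. Apply Theorem~\ref{G} to $f^{-1}$ and $g^{-1}$. If $h$ is not a smooth diffeomorphism, then the stable foliation of $f$ is smooth. This foliation is topologically conjugate to a linear one of quadratic irrational slope. Its return map to a smooth closed transversal is thus a smooth circle diffeomorphism whose rotation number has bounded type. By Herman's theorem~\cite{He}, the return map is smoothly conjugate to a rotation. Hence the transverse invariant measure of $\W^s$, which is unique up to scale, has a smooth positive density. The map $f$ multiplies this measure by $|\lambda|$, as $L$ does. So the unstable multipliers of $f$ are constant, a contradiction. Theorem~\ref{A} is proved.

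For Corollary~\ref{B}, note that by (S2) and (S5) the conjugacy matches the SRB measures if and only if $\log J^uf$ and $(\log J^ug)\circ h$ are cohomologous. Likewise, $m^+$ is the measure of maximal entropy if and only if the unstable multipliers are constant.\qed

\subsection{Jacobian rigidity: proofs of Theorem~\ref{C} and Corollary~\ref{c:both}}

For $d=2$, Theorem~\ref{C} is~\cite[Corollary B]{GLRH} and Corollary~\ref{c:both} is classical. So let $d\ge3$.

Suppose that $\log|\det Df|$ is cohomologous to a constant. The constant must be zero, because $\int|\det Df^n|=\operatorname{vol}(M)$ for all $n$. Then $f$ is conservative. Hence, for dissipative $f$, Theorem~\ref{F} applies to the logarithms of the Jacobians, and $h^{\pm1}$ are uniformly smooth along stable leaves. The stable Jacobians therefore match, and so do the unstable multipliers. We conclude by (S4) and (S3).

Corollary~\ref{c:both} follows from Theorem~\ref{C} if $f$ is dissipative. If $f$ is conservative, its smooth measure is the SRB measure, and Corollary~\ref{B} applies.\qed

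\subsection{Flows with a cross-section: proofs of Theorem~\ref{D} and Addendum~\ref{a:jac}}

Let $M$ be a smooth connected cross-section of $X^t$, with return map $f$ and return time $\varphi$. Then $f$ is a codimension one Anosov diffeomorphism and $\dim M\ge3$. The topological cross-section $\Phi(M)$ of $Y^t$ can be slid along orbits to a smooth one $N$; see~\cite{Sc}. Let $g$ and $\psi$ be its return map and return time. We can write
$$\Phi(x)=Y^{b(x)}(h(x)),\qquad x\in M,$$
where $h$ conjugates $f$ to $g$ and $b$ is continuous, with
\begin{equation}\label{e:b}
b\circ f-b=\varphi-\psi\circ h.
\end{equation}

If $\varphi$ is cohomologous to a constant, then so is $\psi$, and we are in case (2). Otherwise Theorem~\ref{F} shows that $h^{\pm1}$ are uniformly smooth along stable leaves. Summing~\eqref{e:b} over the forward orbits of two points of a stable leaf, we see that $b$ is uniformly smooth along $\W^s$. Thus $\Phi$ is uniformly smooth along weak stable leaves, and by symmetry so is $\Phi^{-1}$.

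If the unstable multipliers match, then $h^{\pm1}$ are uniformly smooth along unstable leaves by (S4). So is $b$, by summing~\eqref{e:b} over backward orbits. Then (S3) gives case (1). If they do not match, then Addendum~\ref{a:flows}(a) gives case (3). Theorem~\ref{D} is proved.

Assume now that the Jacobians match. If $\varphi$ is not cohomologous to a constant, then the stable Jacobians match. Hence so do the unstable multipliers, and we are in case (1). If $\varphi$ is cohomologous to a constant and $f$ is dissipative, then $h$ is smooth by Theorem~\ref{C}, and $b$ is smooth as above. In the remaining case both flows are conservative constant roof suspensions.\qed

\subsection{Flows in dimension three: proof of Theorem~\ref{E}}

If the stable multipliers match as well, then the flows are smoothly orbit equivalent by~\cite[Theorem A.1]{GLRH}. Otherwise, consider the reversed flows, which also have codimension one. By (S4), they satisfy the hypothesis of Addendum~\ref{a:flows}(b). So their weak unstable foliations are smooth, and these are the weak stable foliations of $X^t$ and $Y^t$.\qed

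\section{Examples}\label{s:ex}

\subsection{Constant unstable multipliers}

Let $f$ be a codimension one Anosov diffeomorphism with constant unstable multipliers. We show that the conclusion of Theorem~\ref{A} fails for a suitable $g$.

Compose $h_f$ with a local linear coordinate that is constant on the stable leaves of $L$. The result is constant along $\W^s$. By (S4), it is uniformly smooth along $\W^u$, with non-zero derivative. By (S3) it is smooth, and its differential is a nowhere vanishing closed $1$-form $\omega$ with $f^*\omega=\lambda\omega$.

Let $p$ be a fixed point of $f$. Choose a diffeomorphism $k$ which is $C^1$-close to the identity and supported near $p$, such that
$$k^*\omega=\omega,\qquad k(p)=p,\qquad \det Dk(p)\ne1.$$
Then $g=k\circ f$ is Anosov and conjugate to $f$. Since $g^*\omega=\lambda\omega$, its unstable multipliers are constant. The Jacobians of $f$ and $g$ at $p$ differ, so the conjugacy is not a $C^1$ diffeomorphism.

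\subsection{Perturbing along a smooth foliation}

Case (2) of Theorem~\ref{D} is non-rigid, since any $C^1$-small perturbation of the base map gives a conjugate flow.

Case (3) is non-rigid by the construction of~\cite[Section 9.1]{GLRH}. One adds to $X$ a small smooth vector field tangent to $E^u$, which vanishes on a periodic orbit and changes its unstable multiplier. The new flow permutes the strong unstable leaves exactly as $X^t$ does. So the two flows have the same periods and are conjugate, but the conjugacy is not a $C^1$ diffeomorphism.

Similarly, if $\W^{cs}$ is smooth in Theorem~\ref{E}, one can perturb $X$ inside its leaves so as to change a stable multiplier. The unstable multipliers are derivatives of holonomy maps of $\W^{cs}$, so they do not change.

\subsection{Higher codimension}

Theorem~\ref{A} needs some hypothesis beyond codimension one. Let $f_0$ be an Anosov diffeomorphism of $\T^2$ with non-constant unstable multipliers, and let $f,g$ be as in the first example. Then $f_0\times f$ and $f_0\times g$ have the same, non-constant, unstable eigenvalues. The product conjugacy between them is not smooth.

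\end{document}
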